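\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Ii}{\mathbb{I}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vphi}{\varphi}
\newcommand{\what}{\widehat}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the Fourier transfer principle for short sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan showed that cancellation in short sums of a periodic function passes to its discrete Fourier transform at the cost of a square root, and asked whether this loss can be removed. We find the optimal form of their inequality in all ranges. The loss is unavoidable in their setting, even for trace functions. It reduces to a logarithm when all intervals are controlled, and it disappears for a suitably weighted maximum of partial sums. We then show that the Fourier transform of $\chi(x)e(P(x)/p)$, with $P$ of degree $d\geq 3$, has cancellation in all intervals longer than $p^{1/2-\eta}$, where $\eta\gg 1/(d\log^4d)$. Vinogradov's mean value theorem gives only $\eta$ of order $1/d^2$.
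\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $m\geq 4$ be an integer and let $\vphi:\Zz\to\Cc$ have period $m$. With $e(t)=e^{2\pi it}$ and $e_m(t)=e(t/m)$, its Fourier transform is
$$
\what\vphi(n)=\frac1{\sqrt m}\sum_{h\bmod m}\vphi(h)e_m(nh).
$$
We write $S(\vphi,I)$ for the sum of $\vphi$ over an interval $I$ of $|I|$ integers, and $S(\vphi,t)$, $S(\vphi,-t)$ for its sums over $[1,t]$ and $[-t,-1]$. The letter $c$ denotes any positive upper bound for $\|\vphi\|_\infty$ and $\|\what\vphi\|_\infty$. When $c$ is bounded, the P\'olya--Vinogradov method gives cancellation in intervals somewhat longer than $\sqrt m$. For shorter intervals, one tries to deduce cancellation for $\what\vphi$ from cancellation for $\vphi$. We determine how efficiently this can be done.

\subsection{The transfer principle}

For $1\leq H\leq m/2$, put
$$
\Delta(\vphi,H)=\frac1{\sqrt m}+\max_{1\leq t\leq m/2}\frac{|S(\vphi,t)|+|S(\vphi,-t)|}{c\max(t,H)}.
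$$
The main theorem of Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan \cite[Th.~1.2]{F6} states that
\begin{equation}\label{old}
S(\what\vphi,\pm N)\ll cN^{1/2}m^{1/4}\Delta(\vphi,m/N)^{1/2}\qquad(2\leq N\leq m/2),
\end{equation}
and consequently that
\begin{equation}\label{oldroot}
\Delta(\what\vphi,\sqrt m)\ll\Delta(\vphi,\sqrt m)^{1/2}.
\end{equation}
They prove separately \cite[Th.~1.1]{F6} that sums of length $N\in(\sqrt m,m]$ are $\ll c\sqrt m\log(2N/\sqrt m)$.

Our first result sharpens \eqref{old}. It also covers the common situation in which the bounds for $\vphi$ do not depend on the position of the interval. For this we put
$$
\Delta^*(\vphi,H)=\frac1{\sqrt m}+\max_{|J|\leq H}\frac{|S(\vphi,J)|}{cH}.
$$

\begin{theorem}\label{main}
Let $2\leq N\leq m/2$, and write $\Delta=\Delta(\vphi,m/N)$ and $\Delta^*=\Delta^*(\vphi,m/N)$. Then
\begin{align}
S(\what\vphi,\pm N)&\ll c\sqrt m\,\log\Bigl(1+\Bigl(\frac{N\Delta}{\sqrt m}\Bigr)^{1/2}\Bigr),\label{main1}\\
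S(\what\vphi,\pm N)&\ll c\sqrt m\,\Delta^*\log\Bigl(1+\frac{N}{\sqrt m\,\Delta^*}\Bigr),\label{main2}
\end{align}
with absolute implied constants.
\end{theorem}

Since $\log(1+y)\leq y$ and $\Delta\leq3$, the bound \eqref{main1} contains both theorems of \cite{F6}, up to constants. In \eqref{main2}, the saving is transferred with exponent $1$ in place of $1/2$. Other intervals are reached by multiplying $\vphi$ by an additive character.

\subsection{The loss of precision}

It is asked in \cite[\S1.2]{F6} whether the loss in \eqref{oldroot} can be removed, possibly after replacing $\Delta$ by another quantity. We answer both parts of this question. First, neither bound in Theorem~\ref{main} can be improved, and the exponent in \eqref{oldroot} is the correct one.

\begin{theorem}\label{optimal}
\emph{(1)} Let $N$ be an integer with $256\leq N\leq m/2$, and let $m^{-1/2}\leq\delta\leq\min(1,N/\sqrt m)$. There are functions $\vphi_1$, $\vphi_2$, for which one may take $c=1$, such that
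\begin{align*}
\Delta(\vphi_1,m/N)&\ll\delta,&|S(\what\vphi_1,N)|&\gg\sqrt m\log\bigl(1+(N\delta/\sqrt m)^{1/2}\bigr),\\
\Delta^*(\vphi_2,m/N)&\ll\delta,&|S(\what\vphi_2,N)|&\gg\sqrt m\,\delta\log\bigl(1+N/(\sqrt m\,\delta)\bigr).
\end{align*}

\emph{(2)} Let $p$ be a prime and $v$ an integer with $v_0\leq v\leq p^{1/3}$. There is a sum $\vphi$ of two quadratic phases modulo $p$, with coefficients of modulus $1$, such that (with $c=2$)
$$
\Delta(\vphi,\sqrt p)\ll v^{-1},\qquad\Delta(\what\vphi,\sqrt p)\gg v^{-1/2}.
$$
Here $v_0$ and all implied constants are absolute.
\end{theorem}

The condition $\delta\leq N/\sqrt m$ only excludes cases where Theorem~\ref{main} is trivial. The functions in (2) are trace functions of (reducible) sheaves of rank $2$ and bounded conductor.

On the other hand, a change of quantity removes the loss completely. For $0<\alpha\leq1/2$ and $N>0$, let $\omega(u)=\max(u^\alpha,u^{1-\alpha})$ and
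$$
\Delta_\alpha(\vphi,N)=\max_{a\in\Zz}\ \max_{1\leq|J|\leq m}\ \frac1{N\omega(|J|/N)}\Bigl|\sum_{n\in J}\vphi(n)e_m(an)\Bigr|.
$$
The weight in the definition of $\Delta$ corresponds to the excluded value $\alpha=0$.

\begin{theorem}\label{lossless}
For every function $\vphi$ of period $m$ and every $N>0$, we have
$$
\Delta_\alpha(\what\vphi,N)\asymp\frac{\sqrt m}N\,\Delta_\alpha\Bigl(\vphi,\frac mN\Bigr),
$$
with implied constants depending only on $\alpha$. In particular, $\Delta_\alpha(\what\vphi,\sqrt m)\asymp\Delta_\alpha(\vphi,\sqrt m)$.
\end{theorem}

No pointwise bound is required here. The theorem is an analogue, for arbitrary periodic functions, of van der Corput's $B$-process. For $\alpha=1/2$ it says that square-root cancellation in all twisted partial sums holds for $\vphi$ if and only if it holds for $\what\vphi$.

\subsection{Applications}

The principal application of \eqref{old} in \cite{F6} is to the functions
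\begin{equation}\label{mixed}
\vphi(x)=\chi(x)e_p(P(x)),
\end{equation}
where $p$ is prime, $\chi$ is a multiplicative character and $P\in\Fp[X]$ has degree $d$. (We let the trivial character take the value $1$ at $0$.) By \cite[Th.~3.2, Th.~3.3]{F6}, sums of $\what\vphi$ of length at least $p^{1/2-\eta}$ have cancellation for $\eta<1/(2^d-2)$ if $\chi$ is trivial and $d\geq3$, and for $\eta<1/(8(d^2+d+1))$ if $\chi$ is non-trivial.

The main conjecture in Vinogradov's mean value theorem has since been proved \cite{BDG,Woo}. Inserting the resulting bounds for Weyl sums (see \cite{Bou}, and \cite{Hu} for a recent account) and those of Heath-Brown and Pierce \cite[Th.~1.3]{HBP} into \eqref{old} gives $\eta$ of order $d^{-2}$ in both cases. We gain almost a factor $d$.

\begin{theorem}\label{appl}
There is an absolute constant $\gamma_0>0$ with the following property. Let $d\geq3$, let $\vphi$ be given by \eqref{mixed}, and let
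$$
\eta=\begin{cases}1/(32d)&\text{if $\chi$ is non-trivial and $\deg P\leq d$,}\\
\gamma_0/(d\log^4d)&\text{if $\chi$ is trivial and $\deg P=d$.}\end{cases}
$$
Then, for every interval $I$ with $|I|\leq\sqrt p$, we have
$$
|S(\vphi,I)|+|S(\what\vphi,I)|\ll_dp^{1/2-\eta}.
$$
\end{theorem}

The bound for $\what\vphi$ follows from that for $\vphi$ by \eqref{main2}; the use of \eqref{old} would halve the exponent at $|I|=\sqrt p$. The bounds for $\vphi$ appear to be new as well, and their proofs do not use the mean value theorem. The case of trivial $\chi$, that of Weyl sums with prime denominator, is the hardest result of the paper. It is proved by an entropy argument in Section~\ref{sec-weyl}.

\begin{remark}
Theorem~\ref{appl} is an improvement for large $d$, and for small $d$ the earlier exponents remain better. We have not been able to remove the factor $\log^4d$. We also obtain no cancellation below $\sqrt p$ for general trace functions.
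\end{remark}

\section{Sharp forms of the transfer principle}

Fix a smooth even function $w$, non-increasing on $[0,\infty)$, equal to $1$ on $[-1/2,1/2]$ and to $0$ outside $(-1,1)$. In this section $H=m/N$ and
$$
D_N(y)=\sum_{1\leq n\leq N}e_m(ny).
$$
Summing the geometric series, and using Abel summation for the derivative, we have
\begin{equation}\label{kernel}
D_N(y)\ll\frac m{H+|y|},\qquad D_N'(y)\ll\frac N{H+|y|}\qquad(|y|\leq m/2).
\end{equation}

\subsection{The upper bounds: Proof of Theorem~\ref{main}}

By reflection, it suffices to treat $S(\what\vphi,N)$. For $0<T\leq m/2$, put
$$
G_T(y)=w(y/T)D_N(y),\qquad\Sigma(T)=\frac1{\sqrt m}\sum_{h\in\Zz}\vphi(h)G_T(h).
$$
On $[-m/2,m/2]$ we have a Fourier expansion $w(y/T)=\sum_k\lambda_ke_m(ky)$, in which $\sum_k\lambda_k=1$ and $\lambda_k\ll(T/m)(1+|k|T/m)^{-3}$. Thus $\Sigma(T)=\sum_k\lambda_k\sum_{1\leq n\leq N}\what\vphi(n+k)$. The inner sum differs from $S(\what\vphi,N)$ by at most $2c|k|$, so that
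\begin{equation}\label{trunc}
S(\what\vphi,N)=\Sigma(T)+O(cm/T).
\end{equation}
This is a form of the smoothing used in \cite{F6}. If $T\geq H/6$, then $G_T$ also satisfies the bounds \eqref{kernel}.

To prove \eqref{main1}, let $x=N\Delta/\sqrt m$, so that $x\geq N/m$. For $H/6\leq T\leq m/2$, we separate the term $h=0$ and sum by parts to get
\begin{equation}\label{parts}
\Sigma(T)\ll\frac{cN}{\sqrt m}+\frac1{\sqrt m}\int_0^Tc\Delta\max(t,H)\frac{N\,dt}{H+t}\ll\frac{cN}{\sqrt m}+cxT.
\end{equation}
If $x\leq1$, the required bound is $c\sqrt{mx}$, which is trivial unless $\sqrt{mx}\leq N$. In that case $T=\frac12\sqrt{m/x}$ lies in $[H/2,m/2]$. The bound follows from \eqref{trunc} and \eqref{parts}, since $N/\sqrt m\leq\sqrt N\leq\sqrt{mx}$.

If $x>1$, let $T_1=\sqrt m/2$ and $T_0=T_1/x=H/(2\Delta)\geq H/6$. Then $\Sigma(T_0)\ll c\sqrt m$ by \eqref{parts}, while
$$
\Sigma(T_1)-\Sigma(T_0)\ll c\sqrt m\sum_{T_0/2\leq h\leq T_1}\frac1h\ll c\sqrt m\log(2x).
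$$
Taking $T=T_1$ in \eqref{trunc} completes the proof of \eqref{main1}.

The bound \eqref{main2} is trivial unless $\sqrt m\,\Delta^*\leq N$, and then $T=\sqrt m/(2\Delta^*)$ lies in $[H/2,m/2]$. We cut $\Sigma(T)$ into blocks $j\lfloor H\rfloor\leq h<(j+1)\lfloor H\rfloor$, where $|j|\ll1+T/H$. On the $j$-th block, the supremum and the total variation of $G_T$ are $\ll N/(1+|j|)$, and the partial sums of $\vphi$ are at most $cH\Delta^*$. Hence $\Sigma(T)\ll c\sqrt m\,\Delta^*\log(2+T/H)$, and \eqref{main2} follows from \eqref{trunc}.\qed

\subsection{Extremal functions: Proof of Theorem~\ref{optimal}}

(1) Let $H\leq T_0\leq T\leq m/16$ with $T\geq\sqrt m$, and let $A=\sqrt m/(16T)$. For $-m/2<h\leq m/2$, define
$$
\vphi(h)=g(h)e_m\bigl(-(N+\tfrac12)h\bigr),\qquad g(h)=A\operatorname{sgn}(h)\Bigl(w\Bigl(\frac h{8T}\Bigr)-w\Bigl(\frac h{T_0}\Bigr)\Bigr).
$$
This function is bounded by $A$ and is supported on at most $16T$ classes, so we may take $c=1$. As $g$ has total variation $O(A)$, we have $S(\vphi,J)\ll AH$ whenever $|J|\leq m$. Moreover $S(\vphi,\pm t)=0$ for $t\leq T_0/2$. Therefore
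\begin{equation}\label{exdelta}
\Delta(\vphi,H)\ll m^{-1/2}+AH/T_0,\qquad\Delta^*(\vphi,H)\ll m^{-1/2}+A.
\end{equation}
Evaluating $D_N(h)$ and pairing $h$ with $-h$, we find
$$
S(\what\vphi,N)=\frac1{i\sqrt m}\sum_{0<h<m/2}g(h)\frac{1-\cos(2\pi h/H)}{\sin(\pi h/m)}.
$$
The summands are non-negative, and $g=A$ on $[T_0,4T]$. For $X\geq H\geq2$, the sum of $1-\cos(2\pi h/H)$ over $X\leq h<2X$ is at least $\lfloor X\rfloor-H/2\geq X/6$. It follows that
\begin{equation}\label{exlower}
|S(\what\vphi,N)|\gg A\sqrt m\log(2T/T_0).
\end{equation}

Let $x=N\delta/\sqrt m$. For $\vphi_1$, take $T_0=T=\sqrt{m/x}$ if $x\leq1$, and $T_0=\sqrt m/x$, $T=\sqrt m$ if $x>1$. In both cases $AH/T_0=\delta/16$. For $\vphi_2$, take $T_0=H$ and $T=\min(\sqrt m/\delta,m/16)$, so that $A\asymp\delta$. The hypotheses on $N$ and $\delta$ make these choices admissible, and \eqref{exdelta} and \eqref{exlower} give the result.

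(2) Let $N=\lfloor\sqrt p\rfloor$ and $b=\lfloor\frac14\sqrt{p/v}\rfloor$, and define $\vphi$ by
$$
\what\vphi(n)=e_p\bigl(v(n-N+b)^2\bigr)-e_p\bigl(v(n-N-b)^2\bigr).
$$
Then
$$
S(\what\vphi,N)=\sum_{-b<k\leq b}e_p(vk^2)-\sum_{-N-b<k\leq-N+b}e_p(vk^2).
$$
The first sum has real part at least $b$, and the second is $O(\sqrt p/v)$ by the Kusmin--Landau inequality. Hence $\Delta(\what\vphi,\sqrt p)\gg v^{-1/2}$ if $v_0$ is large.

Put $\psi_a(h)=e_p(-\overline{4v}h^2-ah)$, where a bar denotes a modular inverse. By Fourier inversion, there is a number $\zeta$ of modulus $1$ such that
\begin{equation}\label{twoforms}
\zeta\vphi(h)=\psi_{N-b}(h)-\psi_{N+b}(h)=2i\sin(2\pi bh/p)\psi_N(h).
\end{equation}
Additive reciprocity gives $e_p(-\overline{4v}h^2)=e_{4v}(\bar ph^2)e(-h^2/(4vp))$. Expanding the first factor by means of Gauss sums, we get
$$
\psi_a(h)=\sum_{-2v<j\leq2v}c_je(f_j(h)),\qquad c_j\ll v^{-1/2},\qquad f_j(h)=\frac{jh}{4v}-\frac{ah}p-\frac{h^2}{4vp}.
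$$
Let $|a|\leq2\sqrt p$. On $[-p/2,p/2]$ we have $|f_j'-j/(4v)|\leq1/(2v)$. The sum of $e(f_j(h))$ over a subinterval is thus $O(v/|j|)$ for $|j|\geq3$, by Kusmin--Landau, and $O(\sqrt{vp})$ for $|j|\leq2$, by the second derivative test. So $S(\psi_a,\pm t)\ll\sqrt p$ for $t\leq p/2$. By \eqref{twoforms}, this gives $S(\vphi,\pm t)\ll t/v$ for $vN<t\leq p/2$.

If $a=N$ and $|h|\leq vN$, then $N/(2p)\leq j/(4v)-f_j'(h)\leq3N/(2p)\leq1/(8v)$. Kusmin--Landau now applies for every $j$, and shows that
$$
S(\psi_N,\pm t)\ll v^{-1/2}(\sqrt p+v\log v)\ll\sqrt{p/v}\qquad(t\leq vN).
$$
Summing by parts in \eqref{twoforms}, we obtain $S(\vphi,\pm t)\ll(bt/p)\sqrt{p/v}\ll t/v$ in this range too. Hence $\Delta(\vphi,\sqrt p)\ll1/v$.\qed

\subsection{Removing the loss: Proof of Theorem~\ref{lossless}}

The quantity $\Delta_\alpha$ is unchanged by reflection, by translations and by multiplication by additive characters. The Fourier transform exchanges the last two operations. For the upper bound, it therefore suffices to estimate
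$$
S(\what\vphi,L)=\frac1{\sqrt m}\sum_{-m/2<h\leq m/2}\vphi(h)D_L(h)
$$
for integers $1\leq L\leq m$. Let $K=m/L$ and $M(t)=\Delta_\alpha(\vphi,H)H\omega(t/H)$. By partial summation, the terms with $|h|\leq K$ contribute $\ll LM(4K)/\sqrt m$. In each range $2^jK<\pm h\leq2^{j+1}K$, we write
$$
D_L(h)=\frac{e_m((L+1)h)-e_m(h)}{e_m(h)-1}.
$$
The reciprocal of the denominator has supremum and total variation $\ll2^{-j}L$ in this range, which therefore contributes $\ll2^{-j}LM(2^{j+2}K)/\sqrt m$. Now $\omega(\lambda u)\leq\lambda^{1-\alpha}\omega(u)$ for $\lambda\geq1$, and $u\,\omega(1/u)=\omega(u)$. Summing over $j\geq0$, we get
$$
S(\what\vphi,L)\ll\frac{LM(K)}{\alpha\sqrt m}=\frac{\sqrt m}\alpha\,\Delta_\alpha(\vphi,H)\,\omega(L/N).
$$
This is the upper bound. The lower bound follows on applying it to $\what\vphi$, with $m/N$ in place of $N$.\qed

\section{Applications, I: non-trivial characters}

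\subsection{The transfer step}\label{sec-step}

Suppose that, for all $\vphi$ in one of the two classes of Theorem~\ref{appl}, we have $S(\vphi,I)\ll_dp^{1/2-\eta'}$ whenever $|I|\leq\sqrt p$, where $\eta<\eta'\leq1/2$. We may assume that $p>d$, and take $c=d$ by Weil's bound. Cutting intervals into pieces shows that $\Delta^*(\vphi,H)\ll_dp^{-\eta'}$ for $H\geq\sqrt p$. Then \eqref{main2} gives
$$
S(\what\vphi,N)\ll_dp^{1/2-\eta'}\log p\qquad(2\leq N\leq\sqrt p).
$$
Each class is stable under multiplication by additive characters, so the same bound holds on every interval of length at most $\sqrt p$. Theorem~\ref{appl} is thus reduced to Propositions~\ref{burgess} and~\ref{weyl} below.

\subsection{Mixed character sums}

\begin{proposition}\label{burgess}
Let $d\geq3$ and $\delta=1/(32d-28)$. If $\chi$ is non-trivial, $\deg P\leq d$ and $|I|\leq\sqrt p$, then $S(\vphi,I)\ll_dp^{1/2-\delta}\log p$.
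\end{proposition}

As in \cite{Chang,HBP,Kerr}, we use the method of Burgess. The difference is that we remove the polynomial by a weighted Cauchy--Schwarz inequality. This requires only the number of values taken by the power sums modulo $p$.

\begin{proof}
Implied constants may depend on $d$, and we may assume that $p$ is large. Let $r=4d-4$, $B=\lfloor p^{1/4}\rfloor$ and
$$
F(y)=\max_{\substack{Q\in\Fp[X]\\\deg Q\leq d}}\Bigl|\frac1B\sum_{1\leq b\leq B}\chi(y+b)e_p(Q(b))\Bigr|.
$$
Divide the $r$-element subsets $\sigma$ of $\{1,\dots,B\}$ into classes $\mathcal C$, according to the values of $\sum_{b\in\sigma}b^j$ modulo $p$ for $1\leq j\leq d$. The number of classes is $\ll B^6p^{d-3}\ll B^rp^{-1/2}$. Let $\chi_\sigma(y)=\prod_{b\in\sigma}\chi(y+b)$. Since $\sum_{b\in\sigma}Q(b)$ is constant on each class, we have
$$
F(y)^r\ll B^{-r}\sum_{\mathcal C}\Bigl|\sum_{\sigma\in\mathcal C}\chi_\sigma(y)\Bigr|+B^{-1},
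$$
where the last term accounts for tuples with a repeated entry. As $\sum|\mathcal C|\leq B^r$, it follows that
$$
F(y)^{2r}\ll B^{-r}\sum_{\mathcal C}\frac1{|\mathcal C|}\Bigl|\sum_{\sigma\in\mathcal C}\chi_\sigma(y)\Bigr|^2+B^{-2}.
$$
Weil's bound gives $\sum_y\chi_\sigma(y)\overline{\chi_{\sigma'}(y)}\ll\sqrt p$ for $\sigma\neq\sigma'$, and so
$$
\sum_{y\in\Fp}F(y)^{2r}\ll B^{-r}\sum_{\mathcal C}\bigl(p+|\mathcal C|\sqrt p\bigr)+pB^{-2}\ll\sqrt p.
$$

Let $A=\lfloor p^{1/4-\delta}\rfloor$, and let $\nu(y)$ count the pairs $n\in I$, $1\leq a\leq A$ with $n\equiv ay\pmod p$. We have $\sum\nu(y)\leq A\sqrt p$, and $\sum\nu(y)^2\ll A\sqrt p\log p$ by \cite[Lemma~12.7]{IK}. Shifting $I$ by $ab$, averaging over $a\leq A$ and $b\leq B$, and applying H\"older's inequality, we obtain
$$
|S(\vphi,I)|\leq\frac1A\sum_y\nu(y)F(y)+2AB\ll\sqrt p\,A^{-1/(2r)}\log p+p^{1/2-\delta}.
$$
This suffices, because $(1/4-\delta)/(2r)=\delta$.
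\end{proof}

\section{Applications, II: polynomial phases}\label{sec-weyl}

\begin{proposition}\label{weyl}
There is an absolute constant $\gamma_1>0$ such that, if $P\in\Fp[X]$ has degree $d\geq3$ and $|I|\leq\sqrt p$, then
$$
\sum_{n\in I}e_p(P(n))\ll_dp^{1/2-\gamma_1/(d\log^4d)}.
$$
\end{proposition}

Weyl's inequality gives the bound $O_d(p^{1/2-2^{-d-1}})$, so we need only treat large $d$. We put
$$
\eps=\gamma(\log d)^{-4},\qquad\kappa=\eps d.
$$
Two large absolute constants $C_1$ and $C_2$ will be chosen, in this order. Then $\gamma>0$ is taken small enough, then $d$ large enough (in particular $\kappa\geq2$), and finally $p$ large in terms of $d$. Implied constants without a subscript are absolute and independent of $\gamma$.

\subsection{Reduction to a large value estimate}

Fix $I$. Let $V_k$ be the space of polynomials of degree at most $k$ over $\Fp$, modulo constants, and let $V=V_d$. The translations $U_tQ(X)=Q(X+t)$ are commuting automorphisms of $V$. Put
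$$
\beta(Q)=\frac1{\sqrt p}\Bigl|\sum_{n\in I}e_p(Q(n))\Bigr|\leq1,\qquad\Theta_s=\{Q\in V:\beta(Q)\geq p^{-s\eps}\}.
$$
We need three classical facts. First,
\begin{equation}\label{slide}
|\beta(U_tQ)-\beta(Q)|\leq2|t|/\sqrt p.
\end{equation}
Second, orthogonality and Newton's identities give Mordell's bound $\sum_{Q\in Q_0+V_k}\beta(Q)^{2k}\leq k!\,|I|^k$. Hence
\begin{equation}\label{mordell}
|\Theta_s\cap(Q_0+V_k)|\leq p^{k/2+O(\kappa)}\qquad(Q_0\in V,\ 1\leq k\leq d,\ s\leq5).
\end{equation}
Third, if $Q_1,\dots,Q_{2r}$ are independent copies of a random element $Q$ of $V$ which always satisfies $\beta(Q)\geq\delta$, then
\begin{equation}\label{holder}
\E\,\beta(Q_1+\dots+Q_r-Q_{r+1}-\dots-Q_{2r})\geq\delta^{2r}.
\end{equation}
Indeed, for suitable $\zeta_Q$ of modulus $1$, the function $f(n)=\E\,\zeta_Qe_p(Q(n))$ satisfies $p^{-1/2}\sum_{n\in I}f(n)\geq\delta$. By H\"older's inequality $p^{-1/2}\sum_{n\in I}|f(n)|^{2r}\geq\delta^{2r}$, and expanding the power gives \eqref{holder}.

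The main point is to improve on the exponent $d/2$ in \eqref{mordell}.

\begin{proposition}\label{large}
We have $|\Theta_1|<p^{d/2-\kappa}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{weyl}]
Let $\eta=\eps/(2d)$, and suppose that $\beta(P)\geq p^{-\eta}$. Put $T=\lfloor p^{1/2-\eta}/4\rfloor$ and $r=\lfloor(d-1)/2\rfloor$. For $t\in\{1,\dots,T\}^{2r}$, let
$$
Q_t=\sum_{i=1}^r(U_{t_i}P-U_{t_{r+i}}P)=\sum_{j=1}^{d-1}\frac{P^{(j)}}{j!}\sum_{i=1}^r(t_i^j-t_{r+i}^j)\in V.
$$
By \eqref{slide} and \eqref{holder}, the mean of $\beta(Q_t)$ is at least $2^{-d}p^{-\eps/2}$. So at least $p^{-\eps}T^{2r}$ tuples have distinct entries and satisfy $Q_t\in\Theta_1$.

The derivatives $P',\dots,P^{(d-1)}$ are linearly independent in $V$. If $Q_t=Q_{t'}$, the multisets
$$
\{t_1,\dots,t_r,t'_{r+1},\dots,t'_{2r}\},\qquad\{t'_1,\dots,t'_r,t_{r+1},\dots,t_{2r}\}
$$
therefore have the same power sums modulo $p$ up to order $2r$, and so are equal. Each element of $V$ thus arises from at most $r!^2$ tuples with distinct entries. Hence $|\Theta_1|\gg_dp^{-\eps}T^{d-2}\gg_dp^{d/2-1-2\eps}$, which contradicts Proposition~\ref{large}.
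\end{proof}

From now on we assume that $|\Theta_1|\geq p^{d/2-\kappa}$ and seek a contradiction. We first find a large subset of $\Theta_1$ which is almost closed under addition and almost invariant under many $U_t$. We then replace it by a random variable for which even very long sums of translates have entropy close to $d/2$. Finally we show that such sums must have larger entropy.

\subsection{An almost invariant set}

Let $L=\lceil5\log d\rceil$.

\begin{lemma}\label{struct}
There are a set $A\subset\Theta_1$ with $|A|=p^{d/2+O(\kappa)}$, and a set $\cT$ of at least $p^{1/2-7\eps}$ integers in $[1,\sqrt p)$, such that
$$
|A-A|\leq p^{O(\kappa)}|A|,\qquad|A+U_tA|\leq p^{O(\kappa)}|A|\quad(t\in\cT).
$$
Moreover, $\cT$ contains $t_0,2t_0,4t_0,\dots,2^{L-1}t_0$ for some $t_0$.
\end{lemma}

\begin{proof}
We use Ruzsa's inequalities
$$
|C||X-Y|\leq|X-C||C-Y|,\qquad|X||Y||X+Y|\leq|X-Y|^3,
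$$
and the Balog--Szemer\'edi--Gowers theorem: if $x_1-x_2=x_3-x_4$ has at least $|X|^3/K$ solutions in $X$, with $K\geq2$, then some $A\subset X$ has $|A|\geq K^{-O(1)}|X|$ and $|A-A|\leq K^{O(1)}|X|$. For these, see \cite[Ch.~2]{TV}.

By \eqref{holder}, a proportion at least $p^{-3\eps}$ of the pairs in $\Theta_1$ have their difference in $\Theta_3$. By \eqref{mordell} and Cauchy--Schwarz, the Balog--Szemer\'edi--Gowers theorem applies to $\Theta_1$ with $K=p^{O(\kappa)}$. This provides $A$.

Let $T=\lfloor p^{1/2-2\eps}\rfloor$. For $0\leq t\leq T$, the set $A_t=U_tA$ lies in $\Theta_2$ by \eqref{slide}. Call $t$ and $t'$ \emph{linked} if the mean of $\beta(Q-Q')$ over $A_t\times A_{t'}$ is at least $\frac12p^{-4\eps}$. This relation is symmetric, and it is reflexive by \eqref{holder}. If $n$ integers are pairwise unlinked, then \eqref{holder}, applied to the mixture of the uniform measures on the corresponding sets, gives $p^{-4\eps}\leq1/n+\frac12p^{-4\eps}$. Thus $n\leq2p^{4\eps}$. Take a maximal family of pairwise unlinked integers, and colour each $t\in[0,T]$ by a member of the family to which it is linked. Let $\cT$ be the set of positive differences of integers of the same colour.

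The largest colour class shows that $|\cT|\geq p^{1/2-7\eps}$. Since $(2p^{4\eps})^L<2^{-L}T$, there are $0\leq t<t'\leq2^{-L}T$ such that $2^it$ and $2^it'$ have the same colour for all $0\leq i<L$. We take $t_0=t'-t$.

If $t$ and $t'$ are linked, a proportion at least $p^{-5\eps}$ of the pairs in $A_t\times A_{t'}$ have their difference in $\Theta_5$. By \eqref{mordell}, some set $C=A_t\cap(A_{t'}+z)$ then has at least $p^{-O(\kappa)}|A|$ elements. Hence
$$
|A_t-A_{t'}|\leq|A-A|^2/|C|\leq p^{O(\kappa)}|A|.
$$
By Ruzsa's first inequality, a bound of the same form holds whenever $t$ and $t'$ have the same colour. By the second, it then holds for $|A_t+A_{t'}|=|A+U_{t'-t}A|$.
\end{proof}

\subsection{Polarization}

Shannon entropy $\Hh$ and mutual information $\Ii$ are taken to base $p$, so that entropies on $V$ lie in $[0,d]$. A \emph{source} is a pair $\bY=(Y,W)$ of random variables taking finitely many values, with $Y\in V$. If $y_j$ is the coefficient of $X^j$ in $Y$, we put
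$$
\Hh_j(\bY)=\Hh(y_j\mid y_{j+1},\dots,y_d,W),\qquad\text{so that}\quad\Hh(Y\mid W)=\sum_{j=1}^d\Hh_j(\bY).
$$
Let $G$ be the commutative group of automorphisms $\pm U_t$ of $V$. For a list $\Lambda=(g_1,\dots,g_l)$ of elements of $G$, define
\begin{equation}\label{cube}
h_\Lambda(\bY)=\Hh\bigl(Z\mid(W_\sigma)_\sigma\bigr),\qquad Z=\sum_{\sigma\subset\{1,\dots,l\}}\Bigl(\prod_{i\in\sigma}g_i\Bigr)Y_\sigma,
\end{equation}
where the $(Y_\sigma,W_\sigma)$ are independent copies of $\bY$. Thus $h_\emptyset(\bY)=\Hh(Y\mid W)$, and appending an element to the list gives $h_{\Lambda,g}\geq h_\Lambda$.

Let $t_1$, $t_2$ be independent and uniform in $\cT$, and let $L'=\lceil C_1\log^2d\rceil$. We consider the random list
$$
\Omega=(U_{t_1},U_{t_2},U_{t_0},U_{2t_0},U_{4t_0},\dots,U_{2^{L-1}t_0},\underbrace{-1,\dots,-1}_{L'}).
$$

\begin{lemma}\label{polar}
There are a source $\bY$ and an index $j>0.9d$ such that
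$$
\Hh_j(\bY)\geq0.45,\qquad\E_{t_1,t_2}\,h_\Omega(\bY)\leq0.51d.
$$
\end{lemma}

The two operations in the proof, and the fibring inequality \eqref{fibring}, come from the work of Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}. Raghavan \cite{Rag} used them to pass from small doubling to slow growth of iterated sums. We apply them at random, as in Ar\i kan's polarization \cite{Ari}, which lets us handle the automorphisms at the same time.

\begin{proof}
Given a source $\bY$, an independent copy $(Y',W')$ and $g\in G$, put
$$
\bY^{g,+}=\bigl(Y+gY',(W,W')\bigr),\qquad\bY^{g,-}=\bigl(Y,(W,W',Y+gY')\bigr).
$$
For every list $\Lambda$, we have $h_\Lambda(\bY^{g,+})=h_{\Lambda,g}(\bY)$ and
\begin{equation}\label{fibring}
h_\Lambda(\bY^{g,+})+h_\Lambda(\bY^{g,-})\leq2h_\Lambda(\bY),
\end{equation}
with equality if $\Lambda$ is empty. To see this, form two independent sums $Z$, $Z'$ as in \eqref{cube}, and condition throughout on all $W_\sigma$, $W'_\sigma$. As $G$ is commutative, $Z+gZ'$ is the sum \eqref{cube} formed from the variables $Y_\sigma+gY'_\sigma$. The first term of \eqref{fibring} is therefore $\Hh(Z+gZ')$, and the second is
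$$
\Hh\bigl(Z\mid(Y_\sigma+gY'_\sigma)_\sigma\bigr)\leq\Hh(Z\mid Z+gZ').
$$
Their sum is at most $\Hh(Z,Z')$, as claimed.

Let $\pi$ be the average of three probability measures on $G$: the point mass at $-1$, the law of $U_{t_1}$, and the law of $U_{2^it_0}$ for $i$ uniform in $\{0,\dots,L-1\}$. Let $n=\lceil C_2\log^4d\rceil$. We define a random sequence of sources $\bY_0,\dots,\bY_n$, independent of $t_1$ and $t_2$. For $\bY_0$, we take $Y$ uniform on $A$ and $W$ constant. Given $\bY_i$, we choose independently an element $g_i$ with law $\pi$ and a uniform sign, and put $\bY_{i+1}=\bY_i^{g_i,\pm}$.

\emph{The total drift is small.} Let $f_g=h_g-h_\emptyset\geq0$ and $\mathcal D=\sum_{i<n}f_{g_i}(\bY_i)$. For each fixed $g$ in the support of $\pi$, \eqref{fibring} and Lemma~\ref{struct} give $\E f_g(\bY_i)\leq f_g(\bY_0)\ll\kappa$. Since $g_i$ is independent of $\bY_i$, we get
\begin{equation}\label{drift}
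\E\,\mathcal D\ll n\kappa.
\end{equation}
Let $k=\lceil0.9d\rceil$ and $q(\bY)=\Hh(Y\bmod V_k\mid W)=\sum_{j>k}\Hh_j(\bY)$. We have $q(\bY^{g,+})\geq q(\bY)$, and
$$
q(\bY^{g,-})\geq q(\bY)-\Ii(Y;Y+gY'\mid W,W')=q(\bY)-f_g(\bY).
$$
Also $h_\emptyset(\bY^{g,\pm})=h_\emptyset(\bY)\pm f_g(\bY)$. By \eqref{mordell}, each coset of $V_k$ contains a proportion at most $p^{-(d-k)/2+O(\kappa)}$ of $A$. Hence, for all $i\leq n$,
\begin{equation}\label{stay}
h_\emptyset(\bY_i)\leq\frac d2+O(\kappa)+\mathcal D,\qquad q(\bY_i)\geq\frac{d-k}2-O(\kappa)-\mathcal D.
\end{equation}

\emph{At a typical time, long sums grow little.} Fix a list $\Lambda$, and write $x=h_\Lambda(\bY)$ and $a=h_{\Lambda,g}(\bY)-x\geq0$. By \eqref{fibring}, we have $h_\Lambda(\bY^{g,+})=x+a$ and $h_\Lambda(\bY^{g,-})\leq x-a$. The mean of $(d-h_\Lambda)^2$ over these two sources is thus at least $(d-x)^2+a^2$. As $(d-h_\Lambda)^2$ stays in $[0,d^2]$, we deduce that
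$$
\frac1n\sum_{i<n}\E\int\bigl(h_{\Lambda,g}(\bY_i)-h_\Lambda(\bY_i)\bigr)^2\,d\pi(g)\leq\frac{d^2}n.
$$
We now build $\Omega$ one entry at a time. Each entry is independent of the preceding ones. Its law is at most $3L\pi$ for the $L$ entries $U_{2^it_0}$, and at most $3\pi$ for the others. By Cauchy--Schwarz,
$$
\frac1n\sum_{i<n}\E\,\E_{t_1,t_2}\bigl(h_\Omega(\bY_i)-h_\emptyset(\bY_i)\bigr)\leq\frac{\sqrt3\,d}{\sqrt n}\bigl(L^{3/2}+L'+2\bigr).
$$
We choose $C_2$ so that this is at most $d/2000$. By \eqref{drift}, we also have $\E\,\mathcal D\leq d/2000$ if $\gamma$ is small. For some $i$ and some outcome of the process, the source $\bY=\bY_i$ therefore satisfies
$$
\mathcal D+\E_{t_1,t_2}\bigl(h_\Omega(\bY)-h_\emptyset(\bY)\bigr)\leq d/1000.
$$
Both terms on the left are non-negative. By \eqref{stay}, we conclude that $\E_{t_1,t_2}h_\Omega(\bY)\leq0.51d$ and $q(\bY)\geq0.45(d-k)$, which proves the lemma.
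\end{proof}

\subsection{Growth of entropy: Proof of Proposition~\ref{large}}

We shall use differencing to copy the entropy of one coefficient into all lower coefficients. The operator $(U_{t_0}-1)^k$ is a sum of $2^k$ signed translations, which is too many. The next lemma provides a substitute.

\begin{lemma}\label{prouhet}
For each $0\leq k\leq d$, there is a polynomial $v_k\in\Zz[z]$ of degree at most $d^3$ which vanishes at $z=1$ to order exactly $k$, and whose coefficients have absolute values summing to at most $\exp(O(\log^2d))$.
\end{lemma}

\begin{proof}
Borwein, Erd\'elyi and K\'os \cite{BEK} proved that a polynomial $\sum_{i\leq K}a_iz^i$ with $|a_0|=1$ and all $|a_i|\leq1$ vanishes at $1$ to order at most $\frac{16}7\sqrt K+4\leq7\sqrt K$. Dividing by a power of $z$, we see that this applies to every non-zero polynomial with coefficients in $\{0,\pm1\}$. Let $\mathcal M$ be the set of orders at $1$ of such polynomials of degree at most $d^2$. It contains $0$ and $1$.

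Let $14\leq x\leq d$ be an integer and $K=\lfloor(x/7)^2\rfloor$. Two distinct polynomials of degree less than $K$ with coefficients in $\{0,1\}$ have different $i$-th derivatives at $1$ for some $i\in\mathcal M\cap[0,x]$, namely the order of their difference. These derivatives are integers in $[0,K^{x+1})$. Therefore $2^K\leq K^{(x+1)|\mathcal M\cap[0,x]|}$, and $|\mathcal M\cap[0,x]|\gg x/\log d$.

It follows that $\mathcal M\cup\{d+1,d+2,\dots\}$ has Schnirelmann density $\rho\gg1/\log d$. By Mann's theorem \cite{Mann}, this set is an additive basis of order $\lceil1/\rho\rceil$. So each $k\leq d$ is a sum of $O(\log d)$ elements of $\mathcal M$, and we take for $v_k$ the product of the corresponding polynomials.
\end{proof}

Let $\bY$ and $j$ be given by Lemma~\ref{polar}. Fix $t_1$, $t_2$, and form the sum $Z$ of \eqref{cube} for the list $\Omega$. Take further independent copies $(Y_k,W_k)$ and $(Y'_k,W'_k)$ of $\bY$, and put
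$$
E=\sum_{k=0}^{j-3}E_k,\qquad E_k=v_k(U_{t_0})\Bigl((U_{t_0}-1)^2Y_k+(U_{t_1}-1)(U_{t_2}-1)Y'_k\Bigr).
$$
In the first two steps below, all entropies are conditional on the variables $W$ of all these copies. The copies of $Y$ remain independent under this conditioning.

\emph{Step 1. We have $\Hh(E)\leq h_\Omega(\bY)+1$.}
Expanding, we write $E=R_1+\dots+R_\ell$ with $\ell\leq\exp(O(\log^2d))$. Here each $R_i$ has the form $gY_k$ or $gY'_k$, with
$$
g=\pm U_{at_0+b_1t_1+b_2t_2},\qquad0\leq a\leq d^3+2<2^L,\qquad b_1,b_2\in\{0,1\}.
$$
Every such $g$ is the coefficient of at least $2^{L'-1}$ terms of $Z$. Let $M=\ell d$, and choose $C_1$ so that $2^{L'-1}\geq\ell M$. We can then select disjoint subsums $Z_1,\dots,Z_\ell$ of $Z$, where $Z_i$ consists of $M$ terms with the same coefficient $g$ as $R_i$.

Let $a_s$ be the entropy of a sum of $s$ independent copies of $Y$. The difference $a_{s+1}-a_s$ is the mutual information between one copy and a sum of $s+1$ copies which contains it. By the data processing inequality, it is non-increasing in $s$. As $0\leq a_s\leq d$, we get
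$$
\Hh(R_i+Z_i)-\Hh(Z_i)=a_{M+1}-a_M\leq d/M.
$$
The $Z_i$ and the rest of $Z$ are independent of one another and of the family $(R_i)$. Data processing and subadditivity therefore give
\begin{align*}
\Hh(Z+E)-\Hh(Z)=\Ii(E;Z+E)&\leq\Ii\bigl((R_i)_i;(R_i+Z_i)_i\bigr)\\
&\leq\sum_{i=1}^\ell\bigl(\Hh(R_i+Z_i)-\Hh(Z_i)\bigr)\leq1.
\end{align*}
Since $\Hh(E)\leq\Hh(Z+E)$, the claim follows.

\emph{Step 2. A lower bound for $\Hh(E)$.}
Let $\xi=t_1t_2/t_0^2\in\Fp$ and $\mathcal W=(y_{j+1},\dots,y_d,W)$. With primes denoting an independent copy, put
$$
\theta(\xi)=\Hh(y_j+\xi y'_j\mid\mathcal W,\mathcal W').
$$
The integer $\lambda_k=v_k^{(k)}(1)/k!$ is non-zero and bounded in terms of $d$, so it is prime to $p$. By Taylor's formula, the two operators which define $E_k$ are polynomials in $\partial=d/dX$, with lowest terms
$$
\lambda_kt_0^{k+2}\partial^{k+2}\qquad\text{and}\qquad\xi\lambda_kt_0^{k+2}\partial^{k+2}.
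$$
Let $i=j-k-2$, and condition on the coefficients of $Y_k$ and $Y'_k$ of degree above $j$. These determine the coefficients of $E_k$ of degree above $i$. The coefficient of $X^i$ becomes a constant plus a non-zero multiple of $y_j+\xi y'_j$, where $y_j$, $y'_j$ are the $j$-th coefficients of $Y_k$, $Y'_k$. Hence $\Hh_i(E_k)\geq\theta(\xi)$. Conditioning on the other summands of $E$ shows that $\Hh_i(E)\geq\Hh_i(E_k)$. Summing over $1\leq i\leq j-2$ and using Step 1, we obtain
\begin{equation}\label{growth}
h_\Omega(\bY)\geq(j-2)\theta(\xi)-1.
\end{equation}

\emph{Step 3. The mean of $\theta(\xi)$.}
We now let $t_1$ and $t_2$ vary. Since $1\leq t_1t_2<p$, the divisor bound shows that $\xi$ takes each value with probability at most $p^\eps|\cT|^{-2}\leq p^{-0.99}$.

Given $\mathcal W$ and $\mathcal W'$, let $\mu$, $\mu'$ and $\nu_\xi$ be the conditional laws of $y_j$, $y'_j$ and $y_j+\xi y'_j$. Two distinct pairs $(y,y')$ give the same value of $y+\xi y'$ for at most one $\xi$. Hence, for all $y$, $y'$,
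$$
\E_\xi\,\nu_\xi(y+\xi y')\leq\mu(y)\mu'(y')+p^{-0.99}.
$$
Let $u=\min(1,-\log_p\mu(y_j))$, and let $u'$ be its analogue for the primed copy. These are independent and identically distributed variables in $[0,1]$. As $x\log(1/x)\leq1$ on $(0,1]$, truncating at $1$ lowers the mean by at most $1/\log p$. Thus $\E u\geq\Hh_j(\bY)-1/\log p$, where $\Hh_j(\bY)\geq0.45$. By Jensen's inequality and the bound $\min(u+u',1)\geq u+u'-uu'$, we get
$$
\E_\xi\,\theta(\xi)\geq\E\min(u+u',0.99)-\log_p2\geq0.99\bigl(1-(1-\E u)^2\bigr)-\log_p2\geq0.69
$$
for large $p$.

Inserting this in \eqref{growth}, we find that
$$
\E_{t_1,t_2}\,h_\Omega(\bY)\geq0.69(0.9d-2)-1>0.6d,
$$
which contradicts Lemma~\ref{polar}. This proves Proposition~\ref{large}, and hence Proposition~\ref{weyl}. By Section~\ref{sec-step}, Theorem~\ref{appl} follows, with $\gamma_0=\gamma_1/2$.\qed

\end{document}
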